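\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\Ind}[1]{\mathbf{1}_{\{#1\}}}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[The planar loop-contracting random walk]{Transience of the loop-contracting random walk on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

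\begin{abstract}
The loop-contracting random walk of Ray and Sen moves like a simple random walk, except that every cycle it closes is contracted to a single vertex. It is used to sample the minimal spanning arborescence with exponential weights. We prove that this walk is transient on $\ZZ^2$, where the simple random walk is recurrent. We then show that the wired minimal spanning arborescence of $\ZZ^2$ is a single tree with one end, and that its components have one end in every dimension $d\ge2$. The proof rests on a zero-temperature form of the product-ratio identity of Perrel and Sabot for Dirichlet environments. It bounds the depth of a trap by the error made in a statistical estimation problem. In the plane, the contracted cycles act as short circuits for that problem.
\end{abstract}

\maketitle

\section*{Introduction}

Much of what is known about uniform and minimal spanning trees comes from the algorithms which sample them: loop-erased random walk for the first, invasion percolation for the second. The directed analogue of the minimal spanning tree is the minimal spanning arborescence (MSA). Ray and Sen \cite{RS} observed that, for independent exponential weights, the classical algorithm for the MSA becomes a random walk which contracts its loops. They call it the loop-contracting random walk (LCRW). They proved that it is transient on a class of transient trees. For the complete graph, the local limit and the fluctuations of the total weight of the MSA have since been obtained in \cite{BR,BFK}. None of these results covers the square lattice, and to our knowledge the type of the LCRW on $\ZZ^2$ has remained open.

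This question governs the infinite-volume theory. The MSA has no known monotonicity in the domain, and the results of \cite{RS} on its limit and on its ends all go through transience. The walk is not Markovian on the original graph, and the comparison with electrical networks in \cite{RS} is made on trees. In the plane such a comparison could not prove transience in any case, since the resistance to infinity is infinite.

In this paper we prove that the LCRW on $\ZZ^2$ is transient. We also show that, once its finite clusters are contracted, the MSA is a wired uniform spanning forest. It follows that the planar MSA is one tree with one end.

The starting point is an idea of Perrel and Sabot \cite{PS}. They multiply independent gamma weights by a random gauge factor which leaves their law unchanged, and deduce an explicit conditional law for the ratio of two hitting probabilities. We do the same at zero temperature. Given two vertices $a$ and $b$ of a finite graph, let $h_+$ be the barrier which the walk must overcome to go from $a$ to $b$, and $h_-$ the barrier in the other direction. We prove that $h_+$ is uniform given $h_++h_-$. The gauge transformation behind this fact shifts $h_+$ and preserves all the cycles that the algorithm contracts away from $a$ and $b$. Consequently, $h_+$ is small whenever the shift can be estimated accurately by someone who knows those cycles.

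Linear estimators only give the usual effective resistance, which is not enough in the plane. However, the gauge is constant on a contracted cycle, so such a cycle is a short circuit and improves the estimator. This leads to an alternative at each scale. If the cluster of the origin is unlikely to have that size, the scale contributes little to the barrier. If it is likely, then the resistance seen at all larger scales drops by a definite factor. The total barrier therefore has finite mean. We never need to know which case occurs.

\section{The model and earlier results}

\subsection{Clusters of a weighted graph}

Graphs are connected and locally finite, and may have parallel edges. Each edge is replaced by its two orientations, and $E$ is the resulting set of directed edges. An edge $e$ has tail $\underline e$ and head $\overline e$. For a set $S$ of vertices, $\partial S$ is the set of edges with tail in $S$ and head outside $S$. The graph $G/S$ is obtained by identifying $S$ to one vertex and deleting loops. An edge, or its weight, is \emph{carried} by $S$ if its tail is in $S$.

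Fix weights $w\in\RR^E$ and a finite set $D\subsetneq V$. The MSA of $D$ is the choice of one outgoing edge at each vertex of $D$ which has no cycle and has minimal total weight. It is found by the algorithm of Chu, Liu, Edmonds and Bock (see \cite{Ed} and \cite[Section~3]{RS}). The algorithm keeps a partition of $D$ into \emph{blocks}, which are initially unmarked singletons, and repeats the following step.
\begin{quote}
Choose an unmarked block $S$. Mark $S$ and an edge of $\partial S$ of least current weight, and subtract that weight from all edges of $\partial S$. If the marked edges now form a directed cycle of blocks, merge these blocks into one unmarked block.
\end{quote}
It stops when all blocks are marked.

We need a description of the outcome which does not refer to the order of the steps. For finite non-empty $S\subsetneq V$, define recursively
\begin{equation}\label{eq:y}
y_S=\min_{e\in\partial S}\Big(w_e-\sum_{T\subsetneq S:\ \underline e\in T}y_T\Big).
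\end{equation}
We call $S$ a \emph{cluster} if it is a singleton or if $y_S>0$. This property depends only on the weights carried by $S$.

Let $(z_S)$ be real numbers indexed by the non-empty subsets of $D$, and let $\cC$ consist of the singletons and the sets with $z_S\ne0$. The \emph{reduced weight} of an edge carried by $D$ is $\bar w_e=w_e-\sum_{S\subset D:\,e\in\partial S}z_S$. The edge is \emph{tight} if $\bar w_e=0$. We call $z$ a \emph{certificate} on $D$ if:
\begin{enumerate}
\item[(C1)] $\bar w\ge0$, $z_S\ge0$ when $|S|\ge2$, and any two members of $\cC$ are nested or disjoint;
\item[(C2)] each member of $\cC$ is strongly connected by the tight edges inside it;
\item[(C3)] from each vertex of $D$, a directed path of tight edges leads to $V\setminus D$.
\end{enumerate}
The next lemma is a form of the duality theory of \cite{Ed,Fu}. A proof is given in the appendix.

\begin{lemma}\label{lem:cert}
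For every $w\in\RR^E$, the family $(y_S)_{S\subset D}$ is the unique certificate on $D$. In any run of the algorithm, the amount subtracted at a block $S$ is $y_S$, and every cluster contained in $D$ occurs as a block.
\end{lemma}

\subsection{The loop-contracting random walk}\label{sec:walk}

From now on, the random weights are independent exponential variables of mean one. By lack of memory, at each step the current weights of the edges not yet marked are again independent and exponential of mean one, given the past. The block $S$ being processed thus receives a uniform edge of $\partial S$ and an independent exponential value $y_S$ of rate $|\partial S|$. In particular, almost surely every block is a cluster.

Fix a vertex $o$, and always process the last block of the path of marked edges issued from the block of $o$. The resulting process is the LCRW from $o$: it leaves its current block by a uniform edge, and contracts the cycle it closes, if any. It is \emph{transient} if its path of blocks converges to an infinite path. This is the case as soon as each vertex lies in finitely many clusters.

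The clusters $\{o\}=S_0\subsetneq S_1\subsetneq\cdots$ containing $o$ are exactly the successive first blocks of the walk. Indeed, run the walk until it leaves a finite set $D$, and then complete the algorithm in $D$. The blocks of the walk lead out of $D$, so they are never merged again, and Lemma~\ref{lem:cert} applies.

When $S_j$ is created, it contains all the vertices visited so far. This gives a \emph{Markov property}: given the past, the rest of the process is the LCRW on $G/S_j$ started at $S_j$, with fresh weights. We define the \emph{depth} of $o$ by
$$h=\sum_j y_{S_j}.$$

\subsection{Earlier results}

Let $G$ be infinite. The \emph{wired MSA} of $G$ is the almost sure local limit of the MSA of $D$ as $D\uparrow V$, when this limit exists and does not depend on the exhaustion.

\begin{theorem}[Ray and Sen \cite{RS}]
If the LCRW is almost surely transient from every vertex, then the wired MSA exists. This is the case on every bounded subdivision of a transient tree with no vertex of degree two, and on supercritical Galton--Watson trees.
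\end{theorem}

Assuming transience, they also prove that the components have one end on invariantly non-amenable unimodular graphs of finite mean degree. That result does not apply to $\ZZ^d$.

We shall use the following facts on the wired and free uniform spanning forests (WUSF and FUSF). See \cite{BLPS,LP} for these forests and \cite{AL} for unimodularity.

\begin{theorem}\label{th:usf}
Let $(G,o)$ be an infinite unimodular random rooted graph.
\begin{enumerate}
\item If $G$ is transient, every component of its WUSF has one end almost surely \cite{Hu}.
\item If $G$ is recurrent, its WUSF is a tree with as many ends as $G$, almost surely \cite{vEH}.
\item If $(G,o)$ is a simply connected unimodular random map of finite mean degree, its FUSF is almost surely connected \cite[Section~5.2]{AHNR}.
\end{enumerate}
\end{theorem}

\section{Main results}

\subsection{An identity for the barriers between two vertices}

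Let $G$ be finite and let $a\ne b$ be two vertices. Set
$$h_+=\sum_{S\ni a,\ b\notin S}y_S,\qquad h_-=\sum_{S\ni b,\ a\notin S}y_S,\qquad L=h_++h_-.$$
For $u:V\to\RR$, write $\nabla u(e)=u(\overline e)-u(\underline e)$. We call a measurable function $X:\RR^E\to\RR$ an \emph{estimator} if
$$X(w+\nabla u)=X(w)+u(b)-u(a)$$
whenever $w$ and $w+\nabla u$ have the same clusters inside $V\setminus\{a,b\}$ and $u$ is constant on each of these clusters.

\begin{lemma}[Sum-difference identity]\label{lem:id}
Given $L$, the variable $h_+$ is uniform on $[0,L]$. In particular $h_+$ and $h_-$ have the same law. Moreover, every estimator $X$ satisfies
\begin{equation}\label{eq:est}
\EE[h_+^2]\le4\,\EE[X^2].
\end{equation}
\end{lemma}

The first assertion is the zero-temperature counterpart of the product-ratio identity of \cite{PS}. If $W$ has the gamma law of shape $\varepsilon$, then $-\varepsilon\log W$ is asymptotically exponential as $\varepsilon\to0$. On this scale products become sums, and the generalized inverse Gaussian law of \cite{PS} becomes uniform. We do not use this limit. The lemma is proved directly in Section~\ref{sec:id}.

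\subsection{Transience in the plane}

\begin{theorem}\label{th:main}
On $\ZZ^2$, the depth of the origin has finite mean, and almost surely each vertex lies in finitely many clusters. The loop-contracting random walk is therefore almost surely transient. With positive probability it never returns to its starting point.
\end{theorem}

The proof occupies Section~\ref{sec:plane}. In the scaling just described, the LCRW corresponds to the random walk in Dirichlet environment with all parameters equal to $\varepsilon\to0$; see \cite{RS} for a precise low-temperature statement. It is conjectured in \cite{PS} that this Dirichlet walk is recurrent on $\ZZ^2$ for every $\varepsilon>0$. Theorem~\ref{th:main} shows that the limiting process has the opposite type.

\subsection{Geometry of the minimal spanning arborescence}

When each vertex lies in finitely many clusters, the maximal clusters form a partition $\cP$ of the vertices into finite connected sets. Let $G/\cP$ be the graph obtained by contracting each of them.

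\begin{theorem}\label{th:msa}
Let $G=\ZZ^d$ with $d\ge2$. Given $\cP$, the edges of the wired MSA which join distinct parts form, without their orientation, the WUSF of $G/\cP$. Almost surely every component of the wired MSA has one end. For $d=2$, the wired MSA is almost surely connected.
\end{theorem}

This is proved in Section~\ref{sec:msa}. Our arguments use the exponential law in an essential way. They give no rate of escape, and they do not determine the number of components for $d\ge3$. The analogy with spanning forests suggests the following.

\begin{conjecture}
For $d\ge5$, the wired MSA of $\ZZ^d$ has infinitely many components.
\end{conjecture}

\section{Proof of the sum-difference identity}\label{sec:id}

\subsection{A gauge flow which preserves the clusters}

Let $D=V\setminus\{a,b\}$. Let $w\in\RR^E$ be arbitrary, and let $\bar w$ be its reduced weights on $D$. For $x\in D$, let $d_a(x)\in[0,\infty]$ be the least $\bar w$-length of a directed path from $x$ to $a$ whose other vertices are in $D$. Set $d_a(a)=0$ and $d_a(b)=\infty$. Define $d_b$ in the same way. By (C3), $\min(d_a,d_b)=0$. For $s\in\RR$, put
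$$u^s=\min(d_a,\,d_b+s),\qquad \Phi_sw=w+\nabla u^s.$$
Note that $u^s(a)=0$ and $u^s(b)=s$.

\begin{lemma}\label{lem:flow}
The function $u^s$ is constant on each cluster contained in $D$, and $y_S(\Phi_sw)=y_S(w)$ for all $S\subset D$. The maps $\Phi_s$ form a group. They preserve Lebesgue measure on $\RR^E$ and the sum $\sum_ew_e$.
\end{lemma}

\begin{proof}
For $e$ carried by $D$, we have $u^s(\underline e)\le\bar w_e+u^s(\overline e)$. Equality holds along an optimal path from any vertex of $D$ to $\{a,b\}$. By the inequality, $u^s$ is non-decreasing along tight edges, so by (C2) it is constant on clusters.

It follows that $(y_S(w))_{S\subset D}$ is a certificate for $\Phi_sw$, with reduced weights $\bar w+\nabla u^s$. These weights are non-negative. The tight edges inside clusters remain tight, and the optimal paths provide (C3). By Lemma~\ref{lem:cert}, the values $y_S$ are preserved.

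Since gradients telescope along paths, the distances associated with $\Phi_sw$ are
\begin{equation}\label{eq:dist}
d_a-u^s\qquad\text{and}\qquad d_b+s-u^s.
\end{equation}
The function $u^t$ associated with $\Phi_sw$ is therefore $u^{s+t}-u^s$. This gives $\Phi_t\Phi_s=\Phi_{s+t}$, and $\Phi_0$ is the identity.

By \eqref{eq:y}, $\RR^E$ is a finite union of polyhedra on each of which $\Phi_s$ is affine with an integer linear part. The same is true of its inverse $\Phi_{-s}$. On a polyhedron with non-empty interior, the linear part is thus an integer matrix with integer inverse, and has determinant $\pm1$. Hence the bijection $\Phi_s$ preserves Lebesgue measure. Finally $\sum_e\nabla u^s(e)=0$, because each edge comes with both orientations.
\end{proof}

\begin{lemma}\label{lem:interval}
Let $w\ge0$. Then $\Phi_sw\ge0$ if and only if $-h_+\le s\le h_-$. In that case $h_\pm(\Phi_sw)=h_\pm(w)\pm s$.
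\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:h}
h_+=\min_{\underline e=a}\big(w_e+d_b(\overline e)\big),\qquad h_-=\min_{\underline e=b}\big(w_e+d_a(\overline e)\big).
\end{equation}
Let $\{a\}=T_0\subset\dots\subset T_n$ be the clusters containing $a$ and not $b$. Let $\bar w'$ be the reduced weights on $V\setminus\{b\}$. Give an edge $e$ the length $w_e$ if $\underline e=a$, and $\bar w_e$ if $\underline e\in D$. In both cases this length is $\bar w'_e+\sum_{i:\,e\in\partial T_i}y_{T_i}$. A path from $a$ to $b$ leaves each $T_i$, so it has length at least $h_+$.

Conversely, take a $\bar w'$-tight path from $a$ to $b$, and keep its part starting at its last vertex $v$ in $T_n$. Take a tight path from $a$ to $v$ inside $T_n$, keep its part starting at its last vertex in $T_{n-1}$, and so on. The concatenation is tight and leaves each $T_i$ exactly once, so it has length $h_+$. This proves the first formula in \eqref{eq:h}, and the second is symmetric.

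For $x\in D$, the least weight carried by $x$ is $y_{\{x\}}$, which is preserved. So the weights carried by $D$ stay non-negative. An edge $e$ carried by $a$ gets the weight
$$\min\big(w_e+d_a(\overline e),\ w_e+d_b(\overline e)+s\big).$$
These weights are all non-negative if and only if $s\ge-h_+$. In the same way, the edges carried by $b$ give the condition $s\le h_-$. The last assertion follows from \eqref{eq:dist} and \eqref{eq:h}.
\end{proof}

\subsection{The mixing property}

The next statement is the analogue of the mixing property of \cite{PS}, whose proof there is modelled on \cite[Lemma~3.7]{ST}.

\begin{proposition}\label{prop:mix}
Given $w$, let $\sigma$ be uniform on $[-h_+,h_-]$. Then $\Phi_\sigma w$ has the same law as $w$.
\end{proposition}

\begin{proof}
Let $g\ge0$ be measurable. By Lemma~\ref{lem:interval},
$$\EE[g(\Phi_\sigma w)]=\int_\RR ds\int_{\RR^E}\Ind{w\ge0,\ \Phi_sw\ge0}\,\frac{g(\Phi_sw)}{L(w)}\,e^{-\sum_ew_e}\,dw.$$
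Substitute $w'=\Phi_sw$. This preserves Lebesgue measure, the sum of the weights and $L$. For fixed $w'\ge0$, the set of $s$ such that $\Phi_{-s}w'\ge0$ has length $L(w')$. The integral is therefore $\EE[g(w)]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:id}]
By Proposition~\ref{prop:mix}, $(L,h_+)$ has the law of $(L,h_++\sigma)$. Given $w$, the variable $h_++\sigma$ is uniform on $[0,L]$. This proves the first assertion, and gives $\EE[h_+^2]=\EE[L^2]/3$.

If $X$ is an estimator, then $X(\Phi_\sigma w)=X(w)+\sigma$ by Lemma~\ref{lem:flow}. Hence
$$\EE[X^2]=\EE[(X+\sigma)^2]\ge\EE[\operatorname{Var}(\sigma\mid w)]=\EE[L^2]/12.\qedhere$$
\end{proof}

\subsection{From finite depth to transience}

Infinitely many clusters could have a finite total depth. The identity excludes this.

\begin{proposition}\label{prop:crit}
Let $G$ be infinite, and suppose that the depth of $o$ has finite mean. Then almost surely $o$ lies in finitely many clusters, and with positive probability the walk never returns to $o$.
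\end{proposition}

\begin{proof}
Let $S\subset D$ be finite sets containing $o$. Let $K_D(S)$ be $|\partial S|$ times the probability that the LCRW on $G/S$, started at $S$, leaves $D$ before returning to $S$. Contract $S$ to a vertex $a$ and $V\setminus D$ to a vertex $b$.

Given the trajectory of the walk, $h_+$ is a single exponential variable of rate $|\partial S|$ if the walk reaches $b$ before returning to $a$. Otherwise it is a sum of at least two independent exponential variables. Thus $\PP(h_+\le t)=K_D(S)\,t+O(t^2)$ as $t\to0$. By Lemma~\ref{lem:id}, this probability is also $\EE[\min(1,t/L)]$. Therefore
\begin{equation}\label{eq:K}
K_D(S)=\EE[1/L]\ge\frac1{2\EE[h_+]}\ge\frac1{2\EE[h(S)]},
\end{equation}
where $h(S)$ is the depth of $S$ in $G/S$.

The same computation applies to $h_-$, which has the law of $h_+$. It shows that $K_D(S)$ is the degree of $b$ times the probability that the walk from $b$ enters $S$ before returning to $b$. In particular, $K_D(S)$ is non-decreasing in $S$.

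As $D\uparrow V$, $K_D(S)$ decreases to a limit $K(S)$, and $K(S)/|\partial S|$ is the probability of never returning to $S$. By \eqref{eq:K} and monotonicity, $K(S)\ge K(\{o\})>0$. Then \eqref{eq:K} gives $K(S)\EE[h(S)]\ge1/2$.

Start the walk from $S$ in $G/S$, and let $S=S_0\subsetneq S_1\subsetneq\cdots$ be its first blocks. Given $S_0,\dots,S_j$, the block $S_j$ is the last one with probability $K(S_j)/|\partial S_j|$, and $y_{S_j}$ has mean $1/|\partial S_j|$. The sequence is thus finite with probability
$$\EE\Big[\sum_jK(S_j)\,y_{S_j}\Big]\ge K(S)\,\EE[h(S)]\ge\frac12.$$
For the walk from $o$, the Markov property now shows that the conditional probability of finiteness given $S_0,\dots,S_j$ is at least $1/2$ for all $j$. L\'evy's zero-one law concludes the proof.
\end{proof}

\section{Proof of transience in the plane}\label{sec:plane}

In this section $G=\ZZ^2$ and $o$ is the origin. The letter $C$ denotes absolute constants, and distances are measured in the supremum norm. By Proposition~\ref{prop:crit} and translation invariance, it suffices to prove that $\EE[h]<\infty$. Set
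$$q_k=\PP\big(\text{some cluster containing $o$ has diameter in }[2^k,2^{k+1})\big).$$

\subsection{Observables and resistance at a given scale}

A \emph{flow} is a finitely supported real function $\vartheta$ on the directed edges. We write $\|\vartheta\|$ for its $\ell^2$ norm, and say that it is carried by a set if its support is. Put
$$\Div\vartheta(x)=\sum_{\underline e=x}\vartheta_e-\sum_{\overline e=x}\vartheta_e,\qquad N(\vartheta)=\sum_e\vartheta_e(w_e-1).$$
The variable $N(\vartheta)$ is centred, with $\|N(\vartheta)\|_2=\|\vartheta\|$ and $\|N(\vartheta)\|_4\le2\|\vartheta\|$. Replacing $w$ by $w+\nabla u$ adds $-\sum_xu(x)\Div\vartheta(x)$ to it. In particular, on any finite graph, $N(\vartheta)$ is an estimator when $\Div\vartheta=\delta_a-\delta_b$.

For a finite set $B$, let $\cO_B$ be the $\sigma$-field generated by the variables
$$\Ind{S\text{ is a cluster}}\qquad\text{and}\qquad\Ind{S\text{ is a cluster}}\,N(\vartheta),$$
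where $S\subset B$, the flow $\vartheta$ is carried by $B$, and $\Div\vartheta=0$ outside $S$. These variables depend only on the weights carried by $B$, and $\cO_B$ increases with $B$.

The generators are unchanged when $w$ is replaced by $w+\nabla u$, provided that the clusters in $B$ are unchanged and $u$ is constant on each of them. We always represent an $\cO_B$-measurable variable as a Borel function of finitely many generators, so that it has the same invariance. Hence \emph{subtracting an $\cO_B$-measurable variable from an estimator gives an estimator, when $B$ avoids the sets contracted to $a$ and $b$.}

Let $\theta_B$ be the flow equal to $1/2$ on the rightward edges carried by $B$, to $-1/2$ on the leftward ones, and to zero elsewhere. Define $\theta'_B$ in the same way with upward and downward edges. Set
$$\xi_B=N(\theta_B)-\EE[N(\theta_B)\mid\cO_B],\qquad \xi'_B=N(\theta'_B)-\EE[N(\theta'_B)\mid\cO_B].$$
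For a square $B$ of side $\ell=2^j$, define
$$\rho_j=\ell^{-2}\,\EE[\xi_B^2]\le1/2.$$
This is our resistance at scale $2^j$. It is defined in the spirit of Varadhan's variational formula for non-gradient systems \cite{Va} and of the subadditive quantities of homogenization \cite{AKM}. The variables $\xi_B$ and $\xi'_B$ are centred, and
\begin{equation}\label{eq:xi}
\EE[(\xi'_B)^2]=\rho_j\ell^2,\qquad\EE[\xi_B\xi'_B]=0,\qquad\|\xi_B\|_4=\|\xi'_B\|_4\le3\ell.
\end{equation}
The equalities follow by reflecting $B$ in its diagonal and in its vertical axis. The bound holds because conditional expectation contracts $L^4$.

A \emph{box of level $j$} is a square $2^jz+[0,2^j)^2$ with $z\in\ZZ^2$. Let $\Lambda$ be a square of side $2^n$ tiled by boxes $B$ of level $j$. By independence, $\sum_B\xi_B$ is $N(\theta_\Lambda)$ minus its conditional expectation given $\bigvee_B\cO_B$, a sub-$\sigma$-field of $\cO_\Lambda$. Hence
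\begin{equation}\label{eq:pyth}
\Big\|\sum_B\xi_B-\xi_\Lambda\Big\|_2^2=4^n(\rho_j-\rho_n).
\end{equation}
In particular, the sequence $(\rho_j)$ is non-increasing.

\subsection{Flows ending on a connected set}

Let $\mu_B$ be the uniform probability on $B$. Let $B_0,\dots,B_{n+1}$, with $n\ge0$, be consecutive boxes of side $\ell$ in a row, from left to right. There is a flow with divergence $\mu_{B_0}-\mu_{B_{n+1}}$ of the form
\begin{equation}\label{eq:straight}
\frac1\ell\sum_{p=1}^n\theta_{B_p}+\eta,\qquad\text{where $\eta$ is carried by $B_0\cup B_{n+1}$ and $\|\eta\|\le3$.}
\end{equation}
Indeed, on each of the $\ell$ horizontal lines, let the net flux grow linearly to $1/\ell$ across $B_0$, stay constant, and decrease linearly across $B_{n+1}$. It differs from the net flux of the sum in \eqref{eq:straight} only on edges with an endpoint in $B_0\cup B_{n+1}$, and by at most $1/\ell$. We put each difference on an orientation carried by $B_0\cup B_{n+1}$. The same construction works in the other three directions. We call these flows \emph{straight}.

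Fix a finite connected set $S$. A box is \emph{free} if it is disjoint from $S$. It is \emph{close} if it is free and shares a side with a box of the same level which meets $S$. The next lemma brings mass from close boxes to $S$, while spending little energy very near $S$.

\begin{lemma}\label{lem:funnel}
Let $\ell=2^j$, and suppose that $S$ has diameter at least $2\ell$. Let $m=(m_B)$ be real numbers indexed by the close boxes of level $j$. There are flows $\chi_0,\dots,\chi_j$ such that:
\begin{enumerate}
\item $\Div\sum_i\chi_i=\sum_Bm_B\mu_B$ outside $S$;
\item $\chi_i$ is carried by free boxes of level $i$, within distance $4\ell$ of the boxes with $m_B\ne0$;
\item $\|\chi_i\|\le C\,2^{-(j-i)/8}\,\|m\|$, where $\|m\|^2=\sum_Bm_B^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a close box of level $i$, with $8\le i\le j$. Call \emph{cells} the boxes of level $i-8$, so that $B$ consists of $256\times256$ cells. Let $\widehat B$ be the $5\times5$ array of boxes of level $i$ centred at $B$.

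Start from a point of $S$ in a box adjacent to $B$, and follow a path in $S$ until it is at distance $2^i$. This path stays in $\widehat B$. Up to exchanging the axes, it meets $256$ consecutive rows of cells. Pair these rows with the $256$ columns of cells of $B$.

To each cell of $B$ we assign a route. It follows the column of the cell up or down to the paired row, and then follows that row towards a cell of $\widehat B$ which meets $S$. We stop the route just before the first cell meeting $S$. It then uses only free cells and ends at a close cell. Each cell belongs to at most $2\cdot256$ routes.

Send mass $256^{-2}$ along each route, using straight flows between adjacent cells. We get a flow of norm at most $C$, carried by free cells of $\widehat B$. Its divergence is $\mu_B-\sum_{B'}p_B(B')\mu_{B'}$, where $p_B$ is a probability on the close cells of $\widehat B$ with $p_B\le2/256$.

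Now let $(m_B)$ be weights on the close boxes of level $i$, and add up these flows with coefficients $m_B$. A cell lies in at most $25$ arrays $\widehat B$. So the resulting flow, which we take as $\chi_{i-8}$, has norm at most $C\|m\|$. The new weights $m'=\sum_Bm_Bp_B$ satisfy
$$\|m'\|^2\le25\cdot\frac2{256}\,\|m\|^2\le\frac14\|m\|^2.$$

We iterate from level $j$ until the level is less than $8$. At that point each close box has bounded size. We send the mass of each of its vertices to $S$ along a simple path inside that box and an adjacent one, stopped on reaching $S$, and add this flow to $\chi_0$. The flows not yet defined are set to zero. The norm of the weights is halved every eight levels, which gives (3). The distances travelled form a geometric series, which gives (2).
\end{proof}

In the next two subsections we fix integers $0\le j\le k-4$, and write
$$r=2^k,\quad \ell=2^j,\quad M=r/\ell,\quad Q=[-2r,2r)^2,\quad\Lambda=[-4r,4r)^2.$$
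The \emph{width} of a set is the diameter of its projection on the first axis. A connected set $S\subset Q$ of width at least $r$ meets $M$ consecutive columns of boxes of level $j$. In the $p$-th of these columns from the left, let $A_p$ be the box just above the highest box meeting $S$. The boxes $A_1,\dots,A_M$ are close, and all boxes above them are free.

\subsection{Depth accumulated at one scale}

Let $t_k$ be the sum of $y_S$ over the clusters $S\ni o$ with diameter in $[2^k,2^{k+1})$.

\begin{lemma}\label{lem:time}
We have $\EE[t_k]\le C\,q_k\,(\sqrt{\rho_j}+M^{-1/2})$.
\end{lemma}

\begin{proof}
Such clusters exist with probability $q_k$, and they are all contained in $Q$. Condition on the walk up to the creation of the first one, $S$. Contract $S$ to $a$ and $\ZZ^2\setminus\Lambda$ to $b$. By the Markov property, $t_k$ is dominated by the variable $h_+$ of this finite graph with fresh weights. By symmetry we may assume that $S$ has width at least $r$.

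For each $p\le M$, send mass $1/M$ by a straight flow from $A_p$ up to the first box above $\Lambda$. Add the flows of Lemma~\ref{lem:funnel} with $m_{A_p}=-1/M$. After deleting the loops of the contracted graph, we obtain a flow
$$\vartheta=\frac1r\sum_{B\in\cB}\theta'_B+\chi,\qquad\Div\vartheta=\delta_a-\delta_b.$$
Here $\cB$ is a set of at most $8M^2$ free boxes of level $j$ in $\Lambda$, and $\|\chi\|\le CM^{-1/2}$. Therefore
$$X=N(\vartheta)-\frac1r\sum_{B\in\cB}\EE[N(\theta'_B)\mid\cO_B]=\frac1r\sum_{B\in\cB}\xi'_B+N(\chi)$$
is an estimator, and $\|X\|_2\le\sqrt{8\rho_j}+CM^{-1/2}$. We conclude with \eqref{eq:est}.
\end{proof}

\subsection{Large clusters lower the resistance}

This is the main step.

\begin{lemma}\label{lem:gain}
There is a constant $c_0\in(0,1)$ such that, if $M^{-1/8}\le c_0\rho_j$, then
$$q_k\,\rho_j\le C(\rho_j-\rho_{k+3})+C\sum_{i=0}^j2^{-(k-i)/8}(\rho_i-\rho_{k+3}).$$
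\end{lemma}

\begin{proof}
We build an $\cO_\Lambda$-measurable variable from flows which leave a large cluster and come back to it. We then show that it is correlated with the horizontal noise at level $j$. We may assume that $q_k>0$.

\smallskip\noindent\textbf{Step 1: wires.}
Let $\cW$ be the set of minimal elements, for inclusion, among the clusters contained in $Q$ of width at least $r$. Its members are connected and pairwise disjoint. By symmetry between the axes,
$$\lambda:=\EE|\cW|\ge q_k/2.$$
Below, $S$ ranges over the deterministic connected subsets of $Q$ of width at least $r$, and $I_S=\Ind{S\in\cW}$. The variable $I_S$ is $\cO_\Lambda$-measurable and depends only on the weights carried by $S$. For $S\ne T$, the variables $I_S$ and $I_T$ are independent if $S\cap T=\emptyset$, and have product zero otherwise. Hence $\EE|\cW|^2\le\lambda+\lambda^2$.

Suppose that each $F_S$ depends only on the weights carried by $\ZZ^2\setminus S$. Then
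\begin{equation}\label{eq:second}
\Big\|\sum_SI_SF_S\Big\|_2^2\le2\lambda(1+\lambda)\max_S\|F_S\|_4^2.
\end{equation}
To see this, let $n_S$ be the number of members of $\cW$ disjoint from $S$. By the Cauchy--Schwarz inequality,
$$\Big(\sum_SI_SF_S\Big)^2\le|\cW|\sum_SI_SF_S^2=\sum_SI_S(1+n_S)F_S^2.$$
The pair $(n_S,F_S)$ is independent of $I_S$, and $\|1+n_S\|_2\le2(1+\lambda)$. This gives \eqref{eq:second}.

\smallskip\noindent\textbf{Step 2: a flow from $S$ to itself.}
For $1\le p\le M/4$, consider the following lane of boxes of level $j$. It rises from $A_p$ to the $(M/4+2-p)$-th row above $Q$, runs right to the column of $A_{M+1-p}$, and descends to $A_{M+1-p}$. These lanes are nested arches. They are disjoint and consist of free boxes of $\Lambda$.

Send mass $1/M$ along each lane by three straight flows. Add the flows of Lemma~\ref{lem:funnel} with $m_{A_p}=-1/M$ and $m_{A_{M+1-p}}=1/M$ for $p\le M/4$. We include the remainders $\eta$ of \eqref{eq:straight} in $\chi_j$; their sum has norm at most $CM^{-1/2}$. The result is a flow carried by $\Lambda\setminus S$, with zero divergence outside $S$:
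$$\psi_S=\frac1r\Big(\sum_{B\in\cB_S}\theta_B+\sum_{B\in\cB'_S}\pm\theta'_B\Big)+\sum_{i=0}^j\chi_{S,i}.$$
Here $\cB_S$ and $\cB'_S$ are the interior boxes of the horizontal and vertical segments. Each horizontal segment has $M-2p\ge M/2$ interior boxes, so
$$|\cB_S|\ge M^2/8,\qquad|\cB_S|+|\cB'_S|\le64M^2.$$
The flow $\chi_{S,i}$ is carried by free boxes of level $i$, and
\begin{equation}\label{eq:chi}
\|\chi_{S,i}\|\le C\,2^{-(j-i)/8}M^{-1/2}\le C\,2^{-(k-i)/8}.
\end{equation}

With the same signs as in $\psi_S$, set
$$Z_S=\frac1r\Big(\sum_{B\in\cB_S}\xi_B+\sum_{B\in\cB'_S}\pm\xi'_B\Big),\qquad Y=\sum_SI_SZ_S,\qquad Y_i=\sum_SI_SN(\chi_{S,i}).$$
The variable $I_SN(\psi_S)$ is $\cO_\Lambda$-measurable. It differs from $I_S\big(Z_S+\sum_iN(\chi_{S,i})\big)$ by $I_S$ times a sum of $\cO_B$-measurable variables with $B\subset\Lambda$. Hence $Y+\sum_iY_i$ is $\cO_\Lambda$-measurable.

The terms of $Z_S$ are independent and centred. So \eqref{eq:xi} gives $\EE[Z_S^4]\le C(\rho_j^2+M^{-2})$, which is at most $C\rho_j^2$ by the hypothesis. From \eqref{eq:second} and \eqref{eq:chi} we get
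\begin{equation}\label{eq:normY}
\|Y\|_2\le C\sqrt{\lambda(1+\lambda)\rho_j},\qquad\|Y_i\|_2\le C\sqrt{\lambda(1+\lambda)}\;2^{-(k-i)/8}.
\end{equation}

\smallskip\noindent\textbf{Step 3: correlations.}
For $i\le j$, let $X_i=(8r)^{-1}\sum_B\xi_B$, where the sum is over the boxes of level $i$ in $\Lambda$. Let $X_*=(8r)^{-1}\xi_\Lambda$. By \eqref{eq:pyth},
$$\|X_i\|_2^2=\rho_i,\qquad\|X_i-X_*\|_2^2=\rho_i-\rho_{k+3}=:\delta_i.$$

If $F$ is centred and depends only on the weights carried by the free boxes of level $i$, then
\begin{equation}\label{eq:factor}
\EE[X_iI_SF]=\EE[I_S]\,\EE[X_iF].
\end{equation}
Indeed, the terms of $X_i$ coming from boxes which meet $S$ contribute zero to both sides. The other terms, together with $F$, are independent of $I_S$.

Apply \eqref{eq:factor} with $i=j$ and $F=Z_S$. By \eqref{eq:xi}, the vertical segments do not contribute, and
$$\EE[X_jY]=\sum_S\EE[I_S]\,\frac{|\cB_S|\,\rho_j\ell^2}{8r^2}\ge\frac{\lambda\rho_j}{64}.$$
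Apply it next with $F=N(\chi_{S,i})$. By \eqref{eq:chi},
$$\sum_{i\le j}\big|\EE[X_iY_i]\big|\le C\lambda\sum_{i\le j}2^{-(k-i)/8}\le C\lambda M^{-1/8}\le\frac{\lambda\rho_j}{128},$$
provided that $c_0$ is small enough.

\smallskip\noindent\textbf{Step 4: orthogonality.}
The variable $X_*$ is orthogonal to $L^2(\cO_\Lambda)$, and hence to $Y+\sum_iY_i$. Step 3 and \eqref{eq:normY} therefore give
\begin{align*}
\frac{\lambda\rho_j}{128}&\le\EE[(X_j-X_*)Y]+\sum_{i\le j}\EE[(X_i-X_*)Y_i]\\
&\le C\sqrt{\lambda(1+\lambda)}\,\Big(\sqrt{\rho_j\delta_j}+\sum_{i\le j}2^{-(k-i)/8}\sqrt{\delta_i}\Big).
\end{align*}
We square this inequality. We bound the last sum by the Cauchy--Schwarz inequality, using $\sum_{i\le j}2^{-(k-i)/8}\le CM^{-1/8}\le C\rho_j$. After division by $\lambda(1+\lambda)\rho_j$, we obtain
$$\frac{\lambda}{1+\lambda}\,\rho_j\le C\Big(\delta_j+\sum_{i\le j}2^{-(k-i)/8}\delta_i\Big).$$
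Since $\lambda/(1+\lambda)\ge q_k/3$, the lemma follows.
\end{proof}

\subsection{Summation over the scales}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix an integer $n_0\ge1$ with $2^{-n_0}\le c_0/2$. For $n\ge1$, set
$$k_n=\inf\{k\ge0:\rho_k\le2^{-n}\},\qquad\Delta_n=8(n+n_0),\qquad J_n=[k_n+\Delta_n,\ k_{n+1}+\Delta_{n+1}).$$
We allow $k_n=\infty$, in which case $J_n$ is empty. Since $k_1=0$, the intervals $J_n$ cover all integers $k\ge\Delta_1$.

For $k\in J_n$, Lemma~\ref{lem:time} with $j=k_n$ gives
\begin{equation}\label{eq:tk}
\EE[t_k]\le C\,q_k\,2^{-n/2}.
\end{equation}

Let $J'_n=[k_n+\Delta_n,\,k_{n+1}+\Delta_n)$. It contains all but at most eight elements of $J_n$. For $k\in J'_n$ and $j=k-\Delta_n$, we have $\rho_j>2^{-n-1}$ and $M^{-1/8}=2^{-n-n_0}\le c_0\rho_j$. So Lemma~\ref{lem:gain} applies. Summing it over $k$, with $p=k-i$, we get
$$2^{-n-1}\sum_{k\in J'_n}q_k\le C\sum_{k\in J'_n}(\rho_{k-\Delta_n}-\rho_{k+3})+C\sum_{p\ge\Delta_n}2^{-p/8}\sum_{k\ge p}(\rho_{k-p}-\rho_{k+3}).$$
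The sums over $k$ on the right telescope. The first is at most $(\Delta_n+3)2^{-n}$, and the second is at most $p+3$. The right-hand side is thus at most $Cn2^{-n}$, and
\begin{equation}\label{eq:sumq}
\sum_{k\in J_n}q_k\le Cn.
\end{equation}

Only finitely many sets $S\ni o$ have diameter less than $2^{\Delta_1}$. Each has $\EE[y_S]\le1$ by \eqref{eq:y}. With \eqref{eq:tk} and \eqref{eq:sumq}, this gives
$$\EE[h]\le C+C\sum_{n\ge1}n\,2^{-n/2}<\infty.$$
Proposition~\ref{prop:crit} completes the proof.
\end{proof}

\section{Proof of the results on the minimal spanning arborescence}\label{sec:msa}

We first check that each vertex of $\ZZ^d$ lies in finitely many clusters. For $d=2$ this is Theorem~\ref{th:main}. For $d\ge3$ linear estimators suffice, in the manner of Sabot's use of flows of finite energy \cite{Sa}. Take a unit flow from $o$ to infinity with finite $\ell^2$ norm, and contract the complement of a finite set $D\ni o$. Then \eqref{eq:est} bounds $\EE[h_+^2]$ uniformly in $D$. By monotone convergence $\EE[h^2]<\infty$, and Proposition~\ref{prop:crit} applies.

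The \emph{exit edge} of a cluster $S$ is the almost surely unique minimizer in \eqref{eq:y}. Let $\cP_D$ be the partition of a finite set $D$ into the clusters which are maximal in $D$. We recall the expansion phase of the algorithm (\cite{Ed}, \cite[Section~3]{RS}). The MSA of $D$ consists of the exit edges of the parts of $\cP_D$, together with a spanning tree of each part, determined by the weights which that part carries.

As $D\uparrow\ZZ^d$, the parts of $\cP_D$ meeting a given finite set eventually coincide with those of $\cP$. So the wired MSA has the same description in terms of $\cP$. Let $\fF$ be the set of exit edges of the parts of $\cP$, without their orientation.

\subsection{The conditional law}

\begin{lemma}\label{lem:ust}
Given $\cP_D$, the exit edges of its parts form a uniform spanning tree of the graph obtained by contracting each part, and the complement of $D$, to a vertex.
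\end{lemma}

\begin{proof}
Fix a partition of $D$ and an edge $e_S\in\partial S$ for each part $S$. Suppose that each part $S$ is a cluster with exit edge $e_S$, and that these edges form no cycle of parts. Then the values $y_T$ on subsets of the parts, extended by zero, form a certificate on $D$. By Lemma~\ref{lem:cert}, the partition is $\cP_D$. Conversely, (C3) shows that the exit edges of the parts of $\cP_D$ form no cycle.

Distinct parts carry independent weights. By Section~\ref{sec:walk}, the exit edge of $S$ is uniform in $\partial S$ given that $S$ is a cluster. Every acyclic choice $(e_S)$ therefore occurs, together with the partition, with the same probability
$$\prod_S\frac{\PP(S\text{ is a cluster})}{|\partial S|}.$$
Acyclic choices are in bijection with spanning trees of the contracted graph.
\end{proof}

\begin{lemma}\label{lem:wusf}
Almost surely, the conditional law of $\fF$ given $\cP$ coincides with the WUSF and with the FUSF of $\ZZ^d/\cP$.
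\end{lemma}

\begin{proof}
Let $f$ be an increasing function of finitely many edges, all inside $[-n,n]^d$. Identifying vertices decreases the uniform spanning tree stochastically on the remaining edges (see \cite[Chapters~4 and~10]{LP}). By Lemma~\ref{lem:ust}, the conditional mean of $f$ given $\cP_D$ is therefore at least its mean in the graph where all parts not meeting $[-n,n]^d$ are wired to the complement of $D$.

Multiply this inequality by a bounded non-negative function of the parts meeting a fixed finite set, and take expectations. Let $D\uparrow\ZZ^d$, and then $n\to\infty$. We find that the conditional law of $\fF$ given $\cP$ dominates the WUSF of $\ZZ^d/\cP$. The FUSF also dominates the WUSF.

We finish with the edge-counting argument of \cite{BLPS}. To each of the three forests, add a spanning tree of every part, chosen by the same translation-invariant rule. This gives three translation-invariant spanning forests of $\ZZ^d$ whose components are all infinite. Such a forest has $n^d+O(n^{d-1})$ edges in a cube of side $n$, so its mean degree is $2$.

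The three original forests thus have the same density of edges. By the dominations, they have the same conditional one-edge marginals. Two stochastically ordered laws with the same marginals are equal.
\end{proof}

\subsection{Ends and connectivity}

\begin{proof}[Proof of Theorem~\ref{th:msa}]
The first assertion is contained in Lemma~\ref{lem:wusf}. The wired MSA is obtained from $\fF$ by expanding each vertex into a finite tree. This changes neither the number of components nor their numbers of ends.

Root $\ZZ^d/\cP$ at the part $S$ containing $o$, and bias the law by $1/|S|$. By the mass transport principle on $\ZZ^d$, this gives a unimodular random rooted graph. Its mean degree is finite because $|\partial S|\le2d|S|$. It has one end, because $\ZZ^d$ has one end and the parts are finite and connected. By ergodicity it is either almost surely transient or almost surely recurrent. In both cases, Theorem~\ref{th:usf}(1)--(2) shows that every component of its WUSF has one end.

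Let $d=2$. Contract the chosen spanning tree of each part, and keep the other edges inside the parts as loops. This realizes $\ZZ^2/\cP$ as a simply connected unimodular map of finite mean degree. The loops play no role in spanning forests. By Theorem~\ref{th:usf}(3), the FUSF is connected. By Lemma~\ref{lem:wusf}, so is $\fF$.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:cert}]
Run the algorithm in any order. It terminates, since each merger reduces the number of blocks. Let $z_S$ be the amount subtracted at $S$ if $S$ is a block at some time, and zero otherwise.

Once a vertex has been processed, the current weights it carries stay non-negative. Blocks are nested or disjoint. This gives (C1). A marked edge keeps weight zero, because its block can only be merged along a cycle containing that edge. By induction each block is strongly connected by marked edges, which gives (C2). At the end all blocks are marked and there is no cycle of blocks, which gives (C3). So $z$ is a certificate.

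It remains to show that every certificate $z$ on $D$ equals $y$. We claim that its restriction to the subsets of $D\setminus\{v\}$ is a certificate on $D\setminus\{v\}$, for any $v\in D$.

Let $\{v\}=T_0\subset\dots\subset T_n$ be the members of $\cC$ containing $v$. The restriction can only increase reduced weights, and only on edges which leave some $T_i$. So (C1) is preserved. An edge inside a member of $\cC$ avoiding $v$ leaves no $T_i$, because members are nested or disjoint. So (C2) is preserved.

For (C3), start from any vertex and follow a tight path until it leaves $D$ or is in $T_n$. From a vertex of $T_i\setminus T_{i-1}$, follow a tight path towards $v$ inside $T_i$ until it enters $T_{i-1}$, and repeat. The resulting path reaches $v$ or $V\setminus D$ without leaving any $T_i$. This proves the claim.

Consequently $z$ restricts to a certificate on every non-empty $S\subset D$. For that certificate, the reduced weights on $\partial S$ are non-negative, and one of them is zero by (C3). This says exactly that $z_S$ satisfies the recursion \eqref{eq:y}. Hence $z=y$.
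\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12:1454--1508, 2007.

\bibitem{AHNR} O.~Angel, T.~Hutchcroft, A.~Nachmias and G.~Ray. Hyperbolic and parabolic unimodular random maps. \emph{Geom. Funct. Anal.} 28:879--942, 2018.

\bibitem{AKM} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.

\bibitem{BFK} S.~Bagchi, P.~de~la~Fuente and K.~Krishnan. CLT for the weight of the minimum spanning arborescence on the complete directed graph. arXiv:2611.00698, 2026.

\bibitem{BR} S.~Bagchi and G.~Ray. Oriented minimum spanning tree looks like the uniform spanning tree on the complete graph (at least locally). arXiv:2607.25428, 2026.

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm. Uniform spanning forests. \emph{Ann. Probab.} 29:1--65, 2001.

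\bibitem{Ed} J.~Edmonds. Optimum branchings. \emph{J. Res. Nat. Bur. Standards} 71B:233--240, 1967.

\bibitem{vEH} D.~van~Engelenburg and T.~Hutchcroft. The number of ends in the uniform spanning tree for recurrent unimodular random graphs. arXiv:2301.03875, 2023.

\bibitem{Fu} D.~R.~Fulkerson. Packing rooted directed cuts in a weighted directed graph. \emph{Math. Programming} 6:1--13, 1974.

\bibitem{Hu} T.~Hutchcroft. Interlacements and the wired uniform spanning forest. \emph{Ann. Probab.} 46:1170--1200, 2018.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{PS} A.~Perrel and C.~Sabot. Invariant measure for the process viewed from the particle for 2D random walks in Dirichlet environment. arXiv preprint, January 2025.

\bibitem{RS} G.~Ray and A.~Sen. Minimal spanning arborescence. arXiv:2401.13238, 2024.

\bibitem{Sa} C.~Sabot. Random walks in random Dirichlet environment are transient in dimension $d\ge3$. \emph{Probab. Theory Related Fields} 151:297--317, 2011.

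\bibitem{ST} C.~Sabot and P.~Tarr\`es. The *-Vertex-Reinforced Jump Process. arXiv:2102.08988.

\bibitem{Va} S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In \emph{Asymptotic Problems in Probability Theory: Stochastic Models and Diffusions on Fractals}, pages 75--128. Longman, 1993.

\end{thebibliography}

\end{document}
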